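\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{con*}{Conjecture}
\newtheorem{lem}{Lemma}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{The dual Tverberg theorem for any number of parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Karasev's conjecture that any $(d+1)r$ hyperplanes in general position in $\R^d$ can be split into $r$ simplexes with a common interior point. This was known for prime powers $r$. The same method gives a transversal Tverberg theorem for any numbers of parts, at the cost of some additional points. We show that additional points are necessary, so the Tverberg--Vre\'cica conjecture is false.
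\end{abstract}

\subjclass[2020]{52A35, 52C35, 55M20}
\keywords{Tverberg's theorem, hyperplane arrangements, Tverberg--Vre\'cica conjecture}

\maketitle

\section{Introduction}

We begin with the results and conjectures that this paper is concerned with. The first one is from~\cite{tver1966}.

\begin{thm*}[Tverberg's theorem]
Any $(d+1)(r-1)+1$ points in $\R^d$ can be split into $r$ parts whose convex hulls have a common point.
\end{thm*}

Karasev~\cite{kar2008} found an analogue for hyperplanes. Hyperplanes in $\R^d$ are \emph{in general position} if every $d$ of them meet in a single point and no $d+1$ of them meet. Then every $d+1$ of them are the facet hyperplanes of a unique simplex, which they are said to \emph{form}.

\begin{thm*}[The dual Tverberg theorem for prime powers]
If $r$ is a prime power, then any $(d+1)r$ hyperplanes in general position in $\R^d$ can be split into $r$ groups of $d+1$ that form simplexes with a common interior point.
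\end{thm*}

Conjecture~1 of~\cite{kar2008} says that simplexes with a common point exist for every $r$. It is verified there for $d=2$; see also~\cite{roud1988}. The colorful conjecture of the same paper was disproved in~\cite{ly2018,cs2021}. The closest result for arbitrary $r$ and $d$ is due to Schnider and Sober\'on~\cite{ss2023}, and answers a question of Rousseeuw and Hubert~\cite{ruhu1999}.

\begin{thm*}[Tverberg's theorem for regression depth]
For any $(d+1)(r-1)+1$ hyperplanes in $\R^d$ there are a point $x$ and a partition into $r$ parts such that every ray from $x$ meets, or is parallel to, some hyperplane of each part.
\end{thm*}

Here a part may consist of a single hyperplane through $x$, so this theorem does not provide the simplexes required by Karasev's conjecture.

Another extension of Tverberg's theorem was proposed in~\cite{tv1993}.

\begin{con*}[The Tverberg--Vre\'cica conjecture]
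Let $0\le k<d$ and $m=d-k$. Let $X_0,\ldots,X_k\subset\R^d$ be sets with $|X_l|=(m+1)(r_l-1)+1$. Then each $X_l$ can be split into $r_l$ parts so that one $k$-flat meets the convex hulls of all the parts.
\end{con*}

It holds when all $r_l$ are powers of one prime $p$ and $pm$ is even~\cite{kar2007}; see~\cite{bs2018} for the history.

In this paper we prove Karasev's conjecture, with an interior common point, and we disprove the Tverberg--Vre\'cica conjecture. The sections are as follows.

\begin{itemize}
\item In Section~\ref{results} we formulate the theorems.
\item In Section~\ref{key} we prove a fixed point lemma, which replaces the equivariant topology of~\cite{kar2008}.
\item In Sections~\ref{dualproofs} and~\ref{fixedproofs} we deduce the positive results.
\item In Sections~\ref{affine} and~\ref{counter} we construct the counterexamples.
\item In Section~\ref{questions} we list what remains open.
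\end{itemize}

\section{Main results}
\label{results}

Throughout, $d$ and $r$ are positive integers and $[N]=\{1,\ldots,N\}$.

\begin{thm}[The dual Tverberg theorem]
\label{dual}
Any $(d+1)r$ hyperplanes in general position in $\R^d$ can be split into $r$ groups of $d+1$ that form simplexes with a common interior point.
\end{thm}

If one more hyperplane is given, the common point can be put on the hyperplane that is left over.

\begin{thm}
\label{dualplus}
Let $\mathcal F$ be a family of $(d+1)r+1$ hyperplanes in general position in $\R^d$. Then for some $h\in\mathcal F$ the family $\mathcal F\setminus\{h\}$ can be split into $r$ groups of $d+1$ that form simplexes with a common interior point lying on $h$.
\end{thm}

For families in general position this strengthens the theorem of Schnider and Sober\'on with $r+1$ parts: only one part is a single hyperplane, and parallel rays need not be counted. There is no such statement with two hyperplanes left over. Indeed, among the five side lines of a regular pentagon, no two meet inside the triangle formed by the other three.

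Hyperplanes can also be replaced by convex sets.

\begin{defn}
A family of $d+1$ compact convex sets in $\R^d$ without a common point \emph{surrounds} $x$ if $x$ lies in a bounded component of the complement of their union.
\end{defn}

\begin{thm}
\label{convex}
Let $\mathcal F$ be a family of $(d+1)(r-1)+1$ compact convex sets in $\R^d$, any $d$ or fewer of which have a common point. Then there are a point $x$ and $r$ disjoint subfamilies of $\mathcal F$, each of which either consists of one set containing $x$, or surrounds $x$.
\end{thm}

For prime powers $r$ this was proved in~\cite{kar2012}. The same method gives a common generalization of Brouwer's theorem and a weak form of Tverberg's theorem; compare the central point version in~\cite[Section~8]{kar2008}.

\begin{defn}
A point $x$ is an \emph{$r$-Tverberg point} of a list $p_1,\ldots,p_N$ if $[N]$ can be split into $S_1,\ldots,S_r$ so that $x\in\conv\{p_i: i\in S_j\}$ for all $j$. The list may have repetitions.
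\end{defn}

\begin{thm}
\label{fixed}
Let $B\subset\R^d$ be a nonempty compact convex set, let $N=(d+1)r$, and let $f_1,\ldots,f_N:B\to B$ be continuous. Then some $x\in B$ is an $r$-Tverberg point of $f_1(x),\ldots,f_N(x)$.
\end{thm}

\begin{thm}
\label{transversal}
The conclusion of the Tverberg--Vre\'cica conjecture holds for all $r_0,\ldots,r_k\ge1$ if $|X_l|=(m+1)(r_l-1)+1+km$ for every $l$.
\end{thm}

These two theorems use $d$ and $km$ more points than Tverberg's theorem would suggest. In neither case can the surplus be removed.

\begin{thm}
\label{nofixed}
Suppose $r\ge2$ is not a prime power and $d$ is large enough. Then Theorem~\ref{fixed} fails for $N=(d+1)(r-1)+1$, even for affine maps of a ball.
\end{thm}

\begin{thm}
\label{notv}
Suppose $r_0,r_1\ge2$ are not powers of the same prime, and $m$ is large enough. Then for every $k\ge 2m^2+1$ and all $r_2,\ldots,r_k\ge2$ the Tverberg--Vre\'cica conjecture for $r_0,\ldots,r_k$ fails in $\R^{m+k}$.
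\end{thm}

For example, the conjecture fails for $(3,2,\ldots,2)$ and for $(6,\ldots,6)$. Thus the assumption of a common prime in~\cite{kar2007} cannot be dropped.

\section{A fixed point lemma for partitions}
\label{key}

Following~\cite{kar2008}, we look for a point $x$ that is surrounded by vectors depending on $x$. Partitions are encoded by Sarkaria's linearization~\cite{sar1992,bo1997}. A linear functional on Sarkaria's space is treated as a second variable, as it is in the homological arguments of~\cite{bla2025,ak2026}. We let this functional choose the partition, and apply Brouwer's theorem to both variables at once.

For a Euclidean space $V$ and $v\in V$ put $\hat v=(v,1)\in V\oplus\R$, and put
$$
W_r(V)=\{u=(u_1,\ldots,u_r)\in (V\oplus\R)^r : u_1+\dots+u_r=0\}.
$$
This space has dimension $(\dim V+1)(r-1)$.

Suppose we are given vectors $v_i\in V$, numbers $\rho_i\ge0$ and $c_{ij}\in[0,\delta]$ for $i\in[N]$, $j\in[r]$, and an element $u\in W_r(V)$. Put
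\begin{equation}
\label{scores}
s_{ij}=\langle u_j,\hat v_i\rangle+c_{ij},\qquad
t_{ij}=\rho_i\prod_{j'\ne j}\max\{s_{ij}-s_{ij'},0\}.
\end{equation}
For each $i$ at most one of the numbers $t_{ij}$ is positive. Provided that not all $t_{ij}$ vanish, divide them by their sum to get \emph{weights} $y_{ij}$, and put
\begin{equation}
\label{test}
z=\sum_{i,j}y_{ij}v_i,\qquad
F_j=\sum_i y_{ij}\hat v_i-\frac{\hat z}{r},\qquad
F=(F_1,\ldots,F_r)\in W_r(V).
\end{equation}
If $y_{ij}>0$, then $\langle u_j,\hat v_i\rangle\ge\langle u_{j'},\hat v_i\rangle-\delta$ for all $j'$. Averaging over $j'$ gives $\langle u_j,\hat v_i\rangle\ge-\delta$. Hence
\begin{equation}
\label{outward}
\langle F,u\rangle=\sum_{i,j}y_{ij}\langle u_j,\hat v_i\rangle\ge-\delta .
\end{equation}

The next lemma will ensure that the weights are defined.

\begin{lem}
\label{ties}
Let $J$ be a finite set, and let $Z$ be a subset of a smooth manifold of dimension less than $|J|$. Let $g_{ij}:Z\to\R$, for $i\in J$ and $j\in[r]$, be locally Lipschitz. Then almost every $(c_{ij})\in\R^{J\times[r]}$ has the following property: for each $\zeta\in Z$ there is $i\in J$ such that the $r$ numbers $g_{ij}(\zeta)+c_{ij}$ are pairwise distinct.
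\end{lem}

\begin{proof}
If the property fails at $\zeta$, then there are indices $j(i)\ne j'(i)$ with
$$
c_{i,j'(i)}-c_{i,j(i)}=g_{i,j(i)}(\zeta)-g_{i,j'(i)}(\zeta)\qquad\text{for all } i\in J.
$$
Fix one of the finitely many choices of these indices. The right-hand sides define a locally Lipschitz map $Z\to\R^J$, whose image has measure zero. The left-hand sides define a surjective linear map $\R^{J\times[r]}\to\R^J$. So the bad $(c_{ij})$ form a set of measure zero.
\end{proof}

In the main lemma the vector $v_i(x)$ may not be used when $x$ lies in a prescribed set $\Phi_i$.

\begin{lem}
\label{main}
Let $B\subset\R^d$ be a nonempty compact convex set, $n=(d+1)(r-1)$, and $0<\delta\le\frac1{2r}$. For $i\in[N]$ let $\Phi_i\subseteq B$ be closed, and let $v_i:B\setminus\Phi_i\to\R^d$ be a locally Lipschitz map with $\dist(x+v_i(x),B)\le\delta$. Assume the following.
\begin{itemize}
\item[$(*)$] For every $I\subseteq[N]$, including $I=\emptyset$, the set $\Phi_I=\{x\in B: x\in\Phi_i\text{ for all }i\in I\}$ is covered by finitely many flats of dimension less than $N-n-|I|$. In particular, it is empty if $|I|\ge N-n$.
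\end{itemize}
Then there are $x\in B$ and disjoint nonempty sets $S_1,\ldots,S_r\subseteq\{i: x\notin\Phi_i\}$ such that
$$
\dist\big(0,\conv\{v_i(x): i\in S_j\}\big)\le4r\delta\qquad\text{for all } j.
$$
\end{lem}

\begin{proof}
Put $W=W_r(\R^d)$, so that $\dim W=n$. For each $I$ and each flat $E$ covering $\Phi_I$, apply Lemma~\ref{ties} with $J=[N]\setminus I$,
$$
Z=\{(x,u)\in (E\cap B)\times W: x\notin\Phi_i\text{ for all } i\in J\},
$$
and $g_{ij}=\langle u_j,\hat v_i(x)\rangle$. This is possible because $\dim E+n<|J|$. Choose $c_{ij}\in[0,\delta]$ that are good for all these finitely many applications.

Let $\rho_i(x)=\dist(x,\Phi_i)$, or $\rho_i=1$ if $\Phi_i$ is empty. Define $t_{ij}(x,u)$ by~\eqref{scores}, with $t_{ij}=0$ for $x\in\Phi_i$. These functions are continuous on $B\times W$, since the $v_i$ are bounded. Given $(x,u)$, take $I=\{i:x\in\Phi_i\}$. By the choice of $c_{ij}$, for some $i\notin I$ the numbers $s_{i1},\ldots,s_{ir}$ are distinct, and then one of the $t_{ij}$ is positive. So the weights are defined everywhere. The maps $z$ and $F$ of~\eqref{test}, in which the terms with $x\in\Phi_i$ are omitted, are continuous on $B\times W$.

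Let $D$ be the unit ball of $W$, and let $\pi_B,\pi_D$ be the nearest point projections. By Brouwer's theorem the map
$$
B\times D\to B\times D,\qquad (x,u)\mapsto\big(\pi_B(x+z),\ \pi_D(u-F)\big)
$$
has a fixed point $(x,u)$. The distance to $B$ is a convex function, so at this point
$$
|z|=\dist(x+z,B)\le\sum_{i,j}y_{ij}\dist(x+v_i(x),B)\le\delta .
$$
Moreover, either $F=0$, or $|u|=1$ and $F=-|F|u$. In both cases $|F|\le\delta$, by~\eqref{outward}.

The sets $S_j=\{i:y_{ij}>0\}$ are disjoint, and they contain no $i$ with $x\in\Phi_i$. From $\sum_iy_{ij}\hat v_i=F_j+\hat z/r$ we obtain
$$
\Big|\sum_{i\in S_j}y_{ij}v_i(x)\Big|\le2\delta,\qquad \sum_{i\in S_j}y_{ij}\ge\frac1r-\delta\ge\frac1{2r}.
$$
The lemma follows.
\end{proof}

\section{Proofs of the dual Tverberg theorems}
\label{dualproofs}

Let $h_1,\ldots,h_N$ be hyperplanes in general position, with $N\ge d+1$. Write $h_i=\{\ell_i=0\}$, where $\ell_i(x)=\langle a_i,x\rangle-b_i$ and $|a_i|=1$.

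\begin{lem}
\label{hyper}
Let $\Phi_i\supseteq h_i$ be closed subsets of $\R^d$ that satisfy $(*)$ with $\R^d$ in place of $B$. Then there are $x\in\R^d$ and disjoint sets $S_1,\ldots,S_r\subseteq\{i:x\notin\Phi_i\}$ of size $d+1$ such that, for every $j$, the point $x$ is interior to the simplex formed by $\{h_i\}_{i\in S_j}$.
\end{lem}

\begin{proof}
For $x\notin h_i$ let $v_i(x)=-\sgn(\ell_i(x))\,a_i$. This is the unit normal directed from $x$ towards $h_i$, and it is locally constant. Choose $\delta\le\frac1{2r}$ so that $4r\delta$ is less than the distance from $0$ to any convex hull of a subset of $\{\pm a_1,\ldots,\pm a_N\}$ that does not contain $0$.

Let $b=\max|b_i|$, and let $B$ be the ball of radius $R$ about the origin. We have $\langle x,v_i(x)\rangle\le b$, so $|x+v_i(x)|^2\le R^2+2b+1$ for $x\in B$. Hence $\dist(x+v_i(x),B)\le(2b+1)/(2R)\le\delta$ if $R$ is large. Lemma~\ref{main}, applied to the sets $\Phi_i\cap B$, gives $x$ and $S_1,\ldots,S_r$. By the choice of $\delta$,
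$$
0\in\conv\{v_i(x):i\in S_j\}\qquad\text{for all } j.
$$

By Carath\'eodory's theorem we may assume $|S_j|\le d+1$. Any $d$ normals are linearly independent, so $|S_j|=d+1$ and $\sum_{i\in S_j}\alpha_iv_i(x)=0$ with all $\alpha_i>0$. Therefore the affine functions $\alpha_i\sgn(\ell_i(x))\,\ell_i$, $i\in S_j$, have a constant sum, and they are all positive at $x$. Divided by their sum, they are the barycentric coordinates of the simplex formed by $\{h_i\}_{i\in S_j}$. So $x$ is interior to this simplex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dual}]
Take $\Phi_i=h_i$ in Lemma~\ref{hyper}. Here $N-n=d+1$. By general position $\Phi_I$ is a flat of dimension $d-|I|$ for $|I|\le d$, and is empty otherwise. So $(*)$ holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dualplus}]
The conclusion depends only on the normals and on the set of sign vectors $(\sgn\ell_i(x))_{i\in[N]}$, $x\in\R^d$. These vectors are obtained from the sign vectors of the vertices of the arrangement by replacing the $d$ zeros arbitrarily. So their set is unchanged by a small change of the $b_i$.

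We may therefore assume that no point is equidistant from $d+2$ of the hyperplanes. Indeed, for such a point the corresponding $d+2$ numbers $b_i$ would lie in the image of one of the linear maps $(x,t)\mapsto(\langle a_i,x\rangle\pm t)_i$ from $\R^{d+1}$ to $\R^{d+2}$.

Put
$$
\Phi_i=\{x: |\ell_i(x)|\le|\ell_{i'}(x)|\text{ for all } i'\}.
$$
Now $N-n=d+2$, and $\Phi_I$ is empty for $|I|\ge d+2$. Let $1\le|I|\le d+1$ and $i_1\in I$. The affine functions $\ell_i$, $i\in I$, are linearly independent. So each of the systems $\ell_i=\pm\ell_{i_1}$, $i\in I\setminus\{i_1\}$, defines either the empty set or a flat of dimension $d+1-|I|$. These sets cover $\Phi_I$, and so $(*)$ holds.

Take $x$ and $S_1,\ldots,S_r$ from Lemma~\ref{hyper}. Exactly one index $i_0$ is not used, and $x\notin\Phi_i$ for $i\ne i_0$. Hence $h_{i_0}$ is strictly closer to $x$ than any other hyperplane. The segment from $x$ to its projection onto $h_{i_0}$ then meets no other hyperplane, so this projection is interior to all $r$ simplexes.
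\end{proof}

\begin{proof}[Proof of Theorem~\ref{convex}]
Assume $r\ge2$, and let $\mathcal F=\{K_1,\ldots,K_N\}$. Let $B$ be a $d$-dimensional polytope containing all $K_i$. Let $v_i(x)$ be the vector from $x$ to the nearest point of $K_i$; it is a Lipschitz function of $x$.

Triangulate $B$ with mesh at most $\delta$, and label each vertex by the index of a set $K_i$ nearest to it. Let $g_i$ be the piecewise linear function equal to $1$ at the vertices labeled $i$ and to $0$ at the others. Put $\Phi_i=\{g_i=\max_{i'}g_{i'}\}$. For $I\neq\emptyset$, a $d$-simplex of the triangulation meets $\Phi_I$ only if all elements of $I$ occur among its labels. In that case the intersection lies in a flat of dimension $d+1-|I|$. So $(*)$ holds for $r-1$ parts, for which $N-n=d+2$.

Lemma~\ref{main} gives $x$ and $S_1,\ldots,S_{r-1}$. Choose $i_0$ with $x\in\Phi_{i_0}$. This index is not used, and $x$ is within $\delta$ of a vertex labeled $i_0$. Let $\delta\to0$ along a sequence for which $i_0$ and the $S_j$ are constant and $x$ converges. In the limit, $K_{i_0}$ is a nearest set to $x$, and $0\in\conv\{v_i(x):i\in S_j\}$ for all $j$.

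Shrink each $S_j$ to a minimal set with the last property. If it is a singleton $\{i\}$, then $x\in K_i$. Otherwise the vectors $v_i=v_i(x)$, $i\in S_j$, are nonzero and affinely independent, and a positive combination of them vanishes. Since
$$
\langle p-x,v_i\rangle\ge|v_i|^2>0\qquad\text{for all } p\in K_i,
$$
the sets $K_i$, $i\in S_j$, have no common point. So $|S_j|=d+1$. For $i\in S_j$ choose a point $p_i$ common to the sets $K_{i'}$ with $i'\in S_j\setminus\{i\}$. Any vector $e\ne0$ is, for some $i$, a nonnegative combination of the $v_{i'}$ with $i'\in S_j\setminus\{i\}$, and then $\langle p_i-x,e\rangle>0$. Thus $x$ is interior to the simplex $\conv\{p_i\}$. The facet opposite to $p_i$ lies in $K_i$, so $\{K_i\}_{i\in S_j}$ surrounds $x$.

If $x\in K_{i_0}$, we add $\{K_{i_0}\}$ as the last subfamily. Otherwise $x$ lies in none of the sets, and we move it along a segment to the nearest point $x'$ of $K_{i_0}$. No set is met before $x'$. So each of the $r-1$ subfamilies either still surrounds $x'$, or has a member containing $x'$ and can be replaced by that member. Again $\{K_{i_0}\}$ is the last subfamily.
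\end{proof}

\section{Proofs of Theorems~\ref{fixed} and~\ref{transversal}}
\label{fixedproofs}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Let $v_i$ be a polynomial map that differs from $f_i(x)-x$ by at most $\delta$ on $B$, and let $\Phi_i=\emptyset$. Condition $(*)$ holds since $N-n=d+1$. Apply Lemma~\ref{main} and let $\delta\to0$ along a sequence for which the $S_j$ are constant and $x$ converges. The unused indices can be added to any part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transversal}]
Let $\gamma$ be the canonical bundle over the Grassmannian of $m$-dimensional linear subspaces $V\subseteq\R^d$. The base has dimension $km$, and $w_m(\gamma)^k\neq0$ in cohomology modulo $2$; see~\cite{hil1980} or~\cite[Theorem~8]{kar2008}.

Let $W^l$ be the bundle with fiber $W_{r_l}(V)$. Its total space has dimension $|X_l|-1$. Apply~\eqref{scores} and~\eqref{test} to the orthogonal projections $v_i\in V$ of the points of $X_l$, with $\rho_i=1$. By Lemma~\ref{ties} we can choose $c_{ij}\in[0,\delta]$ so that the weights are defined on all of $W^l$. We obtain continuous fiberwise maps $F^l:W^l\to W^l$ and $z^l:W^l\to\gamma$.

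Let $E$ be the fiberwise product of the unit ball bundles of $W^0,\ldots,W^k$. Consider the following sections of the pullbacks of $\bigoplus_l W^l$ and $\gamma^{\oplus k}$ to $E$:
$$
\sigma_1=\big(F^l(u^l)+2\delta u^l\big)_{l=0}^k,\qquad \sigma_2=\big(z^l(u^l)-z^0(u^0)\big)_{l=1}^k .
$$
At a point of $\partial E$ some $u^l$ has length $1$. By~\eqref{outward}, the corresponding component of $\sigma_1$ has positive inner product with $u^l$. So the linear homotopy from $\sigma_1$ to the tautological section has no zeros on $\partial E$, and the relative Euler class of $\sigma_1$ modulo $2$ is the Thom class. As in~\cite[Sections~6 and~7]{kar2008}, the relative Euler class of $\sigma_1\oplus\sigma_2$ is the product of the Thom class and $w_m(\gamma)^k$. It is nonzero by the Thom isomorphism, so $\sigma_1$ and $\sigma_2$ have a common zero.

At this zero all $z^l$ are equal to one point $z\in V$, and $|F^l|\le2\delta$. Let $\delta\to0$ along a sequence for which $V$, $z$ and the weights converge. In the limit, \eqref{test} shows that $z$ is an $r_l$-Tverberg point of the projection of $X_l$ for every $l$. The flat $z+V^\perp$ is as required.
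\end{proof}

\section{Affine maps without fixed Tverberg points}
\label{affine}

In this section $A=\{0\}$ or $A=\{0,1\}$, and the numbers $r_l\ge2$, $l\in A$, are not all powers of one prime.

Put $Q_l=[2r_l-1]$. Let $Y_l$ be the space of tuples $(y^l_1,\ldots,y^l_{r_l})$ of probability vectors in $\R^{Q_l}$ with disjoint supports. This is the deleted product of a simplex, a cell complex of dimension $r_l-1$. The product of symmetric groups $G=\prod_l\mathfrak S_{r_l}$ permutes the cells of $Y=\prod_lY_l$ freely. It also acts on
$$
U=\bigoplus_{l\in A}\{t\in\R^{r_l}: t_1+\dots+t_{r_l}=0\}.
$$
The following lemma is \"Ozaydin's argument~\cite{oza1987}, applied to a product.

\begin{lem}
\label{ozaydin}
There is a continuous $G$-equivariant map $\varphi=(\varphi^l_j):Y\to U$ such that $\max_{l,j}|\varphi^l_j(y)|=1$ for all $y$.
\end{lem}

\begin{proof}
We need an equivariant map to the sphere $S(U)$. Since $n=\dim Y=\dim U\ge3$, the only obstruction lies in $H^n_G(Y;\pi_{n-1}S(U))$. Let $p$ be a prime and $G_p$ a Sylow $p$-subgroup of $G$. Some $r_l$ is not a power of $p$, so $G_p$ is not transitive on $[r_l]$ and fixes a point of $S(U)$. A constant map is then $G_p$-equivariant, and the obstruction restricts to zero for $G_p$. By the transfer, it is annihilated by the index $[G:G_p]$. These indices have greatest common divisor $1$, so the obstruction is zero.
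\end{proof}

We now imitate $\varphi$ by affine maps. Each time we add a coordinate and $r_l-1$ points, we force this coordinate of a Tverberg point to record some information about the partition. This is related to the constraint method~\cite{bfz2014} and to the configurations of White~\cite{white2017}.

\begin{lem}
\label{maps}
For every large enough $m$ there are affine maps
$$
f^l_i:(\R^m)^A\to\R^m,\qquad l\in A,\quad 1\le i\le(m+1)(r_l-1)+1,
$$
with the following property. There is no $x=(x^l)_{l\in A}$ such that, for each $l\in A$, the point $x^l$ is an $r_l$-Tverberg point of the list $(f^l_i(x))_i$. For fixed $m$, the constant terms and the linear parts of these maps can be made arbitrarily small.
\end{lem}

\begin{proof}
\emph{Step 1: invariant functions.} For $l\in A$ and $q\in Q_l$ put
$$
p^l_q(y)=\sum_j\frac{y^l_j(q)\,\varphi^l_j(y)}{|y^l_j|^2}.
$$
This is a continuous $G$-invariant function on $Y$. The supports of the $y^l_j$ are disjoint, so
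\begin{equation}
\label{recover}
\sum_{q\in Q_l}y^l_j(q)\,p^l_q(y)=\varphi^l_j(y).
\end{equation}

Call a pair $(l,\lambda)$ with $l\in A$ and $\lambda\in[0,1]^{Q_l}$ a \emph{letter}, and put
$$
\psi_{(l,\lambda)}(y)=\max_j\langle\lambda,y^l_j\rangle .
$$
By scaling $\lambda$ and adding constants to it, these values determine the support function of the simplex with vertices $y^l_1,\ldots,y^l_{r_l}$. So the functions $\psi_{(l,\lambda)}$ separate the points of $Y/G$. For a word $\omega$ let $\psi_\omega$ be the product of the functions of its letters, with $\psi_\emptyset=1$. By the Stone--Weierstrass theorem there are a finite set $\Omega$ of nonempty words and real coefficients $\kappa^l_{q,\omega}$ such that
\begin{equation}
\label{approx}
\Big|p^l_q-\sum_{\omega\in\Omega\cup\{\emptyset\}}\kappa^l_{q,\omega}\psi_\omega\Big|\le\frac13\qquad\text{on } Y,\text{ for all } l,q.
\end{equation}
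Enlarge $\Omega$ so that it contains all nonempty initial segments of its words. By adding further one-letter words we can make $m=|\Omega|+1$ any large enough integer.

\emph{Step 2: the maps.} Index the coordinates of $\R^m$ by $\Omega\cup\{*\}$, and let $e_\omega$ be the basis vectors. For $x\in(\R^m)^A$ put $\xi_\emptyset(x)=1$. For a word $\omega\in\Omega$ whose last letter is $(l,\lambda)$, put $\xi_\omega(x)=x^l_\omega$.

The $l$-th list contains one map $f^l_q$ for each $q\in Q_l$, with coordinates
$$
f^l_q(x)_*=\sum_{\omega\in\Omega\cup\{\emptyset\}}\kappa^l_{q,\omega}\,\xi_\omega(x),\qquad
f^l_q(x)_\omega=
\begin{cases}
\lambda(q)\,\xi_{\omega'}(x)&\text{if }\omega=\omega'(l,\lambda),\\
0&\text{otherwise.}
\end{cases}
$$
Here $\omega'(l,\lambda)$ is the word $\omega'$ followed by a letter with the same $l$. The list also contains $r_l-1$ copies of the constant map $Le_\omega$ for each $\omega\in\Omega$, where $L>0$ is a parameter. Its length is
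$$
2r_l-1+(m-1)(r_l-1)=(m+1)(r_l-1)+1.
$$

\emph{Step 3: large $L$ works.} Suppose a point $x$ as in the statement exists for a sequence of values $L\to\infty$. The $j$-th part of the $l$-th list gives a convex combination
\begin{equation}
\label{comb}
x^l=\sum_{q\in Q_l}\alpha^l_j(q)\,f^l_q(x)+\sum_{\omega\in\Omega}\beta^l_j(\omega)\,Le_\omega .
\end{equation}
For fixed $l$ the vectors $\alpha^l_j$ have disjoint supports. For each $l$ and $\omega$ some part contains no copy of $Le_\omega$, and for this part $\beta^l_j(\omega)=0$. Using this part and induction on the length of $\omega$, we get $x^l_\omega\in[0,1]$ for all $l$ and $\omega$. Then~\eqref{comb} shows that all $\beta^l_j(\omega)\le1/L$ and that the $x^l_*$ are bounded.

Pass to a subsequence for which the partitions are constant, $x$ converges, and $\alpha^l_j\to y^l_j$. Then $y=(y^l_j)\in Y$. From now on $x$ denotes the limit. For $\omega=\omega'(l,\lambda)$, the $\omega$-coordinate of~\eqref{comb} gives
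$$
\xi_\omega(x)\ge\langle\lambda,y^l_j\rangle\,\xi_{\omega'}(x)\qquad\text{for all } j,
$$
with equality for some $j$. Since $\xi_{\omega'}(x)\ge0$, this means $\xi_\omega(x)=\psi_{(l,\lambda)}(y)\,\xi_{\omega'}(x)$. By induction $\xi_\omega(x)=\psi_\omega(y)$ for all $\omega\in\Omega$.

Now the $*$-coordinate of~\eqref{comb}, together with~\eqref{recover} and~\eqref{approx}, gives
$$
|x^l_*-\varphi^l_j(y)|\le\tfrac13\qquad\text{for all } l,j.
$$
Averaging over $j$ yields $|x^l_*|\le\frac13$. Hence $|\varphi^l_j(y)|\le\frac23$ for all $l$ and $j$, contrary to Lemma~\ref{ozaydin}. So the maps have the required property for some $L$, which we fix.

\emph{Step 4: scaling.} Number the coordinates by $1,\ldots,m$ in order of increasing word length, with $*$ last. Each coordinate of $f^l_i(x)$ depends only on earlier coordinates of the points $x^{l'}$. In every copy of $\R^m$ multiply the $t$-th coordinate by $\theta^t$, where $\theta>0$. This linear change preserves Tverberg points. It multiplies every constant term and every nonzero matrix entry by a positive power of $\theta$, so they all tend to zero with $\theta$.
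\end{proof}

\begin{proof}[Proof of Theorem~\ref{nofixed}]
Apply Lemma~\ref{maps} with $A=\{0\}$, $r_0=r$ and $m=d$. When the maps are small enough, they take the unit ball into itself.
\end{proof}

\section{Proof of Theorem~\ref{notv}}
\label{counter}

The sets $X_0$ and $X_1$ will encode the maps of Lemma~\ref{maps}. Each of the other sets will impose a linear relation on a transversal flat, by means of the following lemma.

\begin{lem}
\label{repeat}
Let $o,p_0,\ldots,p_m\in\R^m$, where $p_0,\ldots,p_m$ are affinely independent, and let $r\ge2$. List $o$ once and each $p_i$ exactly $r-1$ times. Then every $r$-Tverberg point $z$ of this list is a $2$-Tverberg point of $o,p_0,\ldots,p_m$.
\end{lem}

\begin{proof}
There are $r-1$ parts without $o$, so $z$ lies in the simplex $\conv\{p_i\}$. Let $C$ be the vertex set of the smallest face containing $z$. Each of these $r-1$ parts contains a copy of every vertex in $C$, so the remaining part contains none. Thus $z$ lies both in $\conv C$ and in the convex hull of $o$ and the vertices outside $C$.
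\end{proof}

It is enough to construct a counterexample with repeated points. Indeed, if the conclusion of the conjecture held for arbitrarily small perturbations of it, then by compactness it would hold in the limit.

We identify $\R^{m+k}$ with the hyperplane $\{\sum_ls_l=1\}$ in the space of pairs $(z,s)\in\R^m\times\R^{k+1}$. A vector with $\sum_ls_l>0$ represents the point of this hyperplane on the same ray. A $k$-flat spans a linear subspace $\Lambda$ of dimension $k+1$. The flat meets the convex hull of some points if and only if $\Lambda$ meets the convex hull of the vectors representing them. Let $e_0,\ldots,e_k$ be the standard basis of $\R^{k+1}$.

\emph{The sets $X_2,\ldots,X_k$.} Let $E_{tt'}$ be the $m\times m$ matrix units. The $m^2$ matrices $E_{tt}$ and $E_{tt}+E_{tt'}$, $t'\ne t$, are projections of rank one, and they span the space of all $m\times m$ matrices. Since $k-1\ge2m^2$, we can assign to each $g\in\{2,\ldots,k\}$ one of these projections $P_g$ and an index $l(g)\in\{0,1\}$ so that all $2m^2$ combinations occur.

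Let $S_g\subset\im P_g$ and $T_g\subset\ker P_g$ be the vertex sets of a segment and of an $(m-1)$-simplex, both centered at the origin and contained in the unit ball. These $m+2$ points have a unique affine dependence up to a factor, and it is positive on $S_g$ and negative on $T_g$. Choose $0<\varepsilon\le\frac12$ so that, for every $g$, this remains true when $T_g$ is translated by any vector of length at most $2\varepsilon$. After such a translation any $m+1$ of the points are affinely independent, and $(S_g,T_g)$ is still the only Radon partition.

The list $X_g$ consists of the vectors
$$
(z,\ e_g)\quad\text{for } z\in S_g,\qquad (z,\ e_g-\varepsilon e_{l(g)})\quad\text{for } z\in T_g,
$$
where one vector is taken once and each of the others $r_g-1$ times. Its length is $(m+1)(r_g-1)+1$.

\emph{The sets $X_0$ and $X_1$.} Take the maps of Lemma~\ref{maps} with $A=\{0,1\}$. If they are small enough, each of them can be written as
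$$
f^l_i(x^0,x^1)=b+\sum_{g=2}^k\tau_g\,\varepsilon P_g\,x^{l(g)},\qquad |b|\le1,\quad\sum_g|\tau_g|\le\varepsilon,
$$
where $b$ and the $\tau_g$ depend on $l$ and $i$. For this map we put the vector $(b,\ e_l-\sum_g\tau_ge_g)$ into $X_l$.

\emph{There is no transversal.} Suppose a subspace $\Lambda$ and partitions as in the conjecture exist. For $0\le l\le k$, every vector $(z,s)$ of $X_l$ satisfies $|z|\le1$ and $\|s-e_l\|_1\le\frac12$. The subspace $\Lambda$ meets $\conv X_l$, so it contains a vector $(z^{l},s^{l})$ satisfying the same inequalities. The vectors $s^0,\ldots,s^k$ form a strictly diagonally dominant matrix, hence a basis of $\R^{k+1}$. Therefore $\Lambda$ is a graph: it is the kernel of a linear map
$$
R(z,s)=z-\sum_{l=0}^ks_lx^l,\qquad x^0,\ldots,x^k\in\R^m .
$$
From $R(z^l,s^l)=0$ we get $|x^l|\le1+\frac12\max_{l'}|x^{l'}|$. So $|x^l|\le2$ for all $l$.

By assumption, $0$ is an $r_l$-Tverberg point of $R(X_l)$ for every $l$. For $g\ge2$ the list $R(X_g)$ consists of copies of the points of
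$$
S_g-x^g\qquad\text{and}\qquad T_g-x^g+\varepsilon x^{l(g)}.
$$
Here $T_g$ is translated relative to $S_g$ by a vector of length at most $2\varepsilon$. By Lemma~\ref{repeat} and the choice of $\varepsilon$, the origin lies in the convex hulls of both sets. Hence $x^g\in\im P_g$ and $x^g-\varepsilon x^{l(g)}\in\ker P_g$, which gives
$$
x^g=\varepsilon P_g\,x^{l(g)}.
$$
Consequently, for $l\in\{0,1\}$ the map $R$ takes the vector of $X_l$ corresponding to $f^l_i$ to
$$
b-x^l+\sum_g\tau_gx^g=f^l_i(x^0,x^1)-x^l .
$$
So $x^l$ is an $r_l$-Tverberg point of $(f^l_i(x^0,x^1))_i$ for both $l=0$ and $l=1$. This contradicts Lemma~\ref{maps} and proves Theorem~\ref{notv}. \qed

\section{Some open questions}
\label{questions}

The numbers of hyperplanes in Theorems~\ref{dual} and~\ref{dualplus} clearly cannot be reduced. For Theorem~\ref{fixed}, with $r$ not a prime power and $d$ large, we have only shown that the least admissible $N$ lies between $(d+1)(r-1)+2$ and $(d+1)r$. The least admissible surplus in Theorem~\ref{transversal} is not determined either.

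The proof of Theorem~\ref{notv} gives no explicit bound on $m$, and it needs large $k$. It would be interesting to know whether the Tverberg--Vre\'cica conjecture already fails for line transversals. The case of powers of one odd prime with odd $m$ is not covered by~\cite{kar2007} or by Theorem~\ref{notv}.

Finally, our method does not remove the prime power assumption from the colorful dual Tverberg theorem~\cite[Theorem~5]{kar2008}, because the weights~\eqref{scores} may put many hyperplanes of one color into the same part.

\end{document}
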